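\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Optimal $W^{2,q}$ regularity of the extremal solutions]{Optimal $W^{2,q}$ regularity of the extremal solutions in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u^\ast$ be the extremal solution of $-\Delta u=\lambda f(u)$ with zero Dirichlet data in a smooth bounded domain $\Omega\subset\real^N$, where $f$ is positive, nondecreasing, convex and superlinear. For all sufficiently large $N$ we prove that $u^\ast\in W^{2,q}_{\loc}(\Omega)$ for every $q<2N/(N-2\sqrt{N-1})$. This is the range known for radial solutions, and it is optimal.

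In every dimension $N\geq 3$, and without convexity of $f$, we obtain the range $q<2\sqrt N/(\sqrt N-\sqrt2)$. Both results hold up to the boundary if $\Omega$ is convex. They follow from interior estimates for semistable solutions which do not depend on the nonlinearity.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\real^N$ be a smooth bounded domain and let $\lambda\geq0$. We study the problem
$$
\left\{
\begin{array}{ll}
-\Delta u=\lambda f(u)\ \ \ \ & \mbox{ in } \Omega,\\
u\geq 0 & \mbox{ in } \Omega,\\
u=0 & \mbox{ on } \partial\Omega,
\end{array}
\right. \eqno{(P_\lambda)}
$$
under the usual hypotheses
\begin{equation}\label{hyp}
f\in C^1([0,\infty)) \mbox{ is nondecreasing and convex},\quad f(0)>0,\quad \lim_{t\to\infty}\frac{f(t)}{t}=\infty .
\end{equation}
For $\lambda$ below a finite threshold $\lambda^\ast>0$ there is a minimal classical solution $u_\lambda$. As $\lambda\uparrow\lambda^\ast$ these solutions increase to a weak solution $u^\ast\in L^1(\Omega)$, the extremal solution. This construction does not need the convexity of $f$ (see \cite{Bre,BV,Dup} and \cite[Proposition 5.1]{CC}).

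Brezis and V\'azquez \cite{BV,Bre} asked how regular $u^\ast$ must be for a general $f$. Cabr\'e and Capella \cite{CC} answered the question in a ball (see also \cite{V1}). There $u^\ast$ is bounded if $N\leq 9$, and for $N\geq 10$ it belongs to $W^{2,q}$ whenever
\begin{equation}\label{qN}
q<q_N:=\frac{2N}{N-2\sqrt{N-1}} .
\end{equation}
The exponent $q_N$ governs the radial theory. Indeed, $q_N>N/2$ exactly when $N\leq9$, and the optimal integrability of $u^\ast$ and of $\nabla u^\ast$ follows from (\ref{qN}) by the Sobolev embedding. The exponent cannot be improved. For $N\geq 11$, $\Omega=B_1$ and $f(t)=(1+t)^p$ with $p=\frac{N-2\sqrt{N-1}}{N-2\sqrt{N-1}-4}$, one has by \cite{BV}
\begin{equation}\label{example}
u^\ast(x)=|x|^{2-N/2+\sqrt{N-1}}-1\notin W^{2,q_N}_{\loc}(B_1).
\end{equation}

Without symmetry, the boundedness of $u^\ast$ was proved by Nedev \cite{Ne} for $N\leq 3$. For $N=4$ it is due to Cabr\'e \cite{C4} in convex domains and to Villegas \cite{V2} in general. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} reached the optimal dimension $N=9$, and Le \cite{Le} has removed the convexity of $f$ from their theorem. For $N\geq10$, it is shown in \cite{CFRS} that $u^\ast\in W^{1,2+\gamma}$ for some $\gamma>0$. Optimal Morrey estimates were obtained by Peng, Zhang and Zhou \cite{PZZ}. Huang, Zhou and Zou \cite{HZZ} have extended the interior theory to nonlinearities of any sign, and they announce the optimal $L^p$ estimate for the solution itself.

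Less is known about second derivatives. Villegas \cite{V2} proved for $N\geq5$ that $u^\ast\in W^{2,\frac N{N-2}}(\Omega)$, and that $u^\ast\in W^{2,\frac{4N}{3N-4}}(\Omega)$ if $\Omega$ is convex. Both exponents are smaller than $2$. Figalli and Franceschini \cite{FF} have proved a universal $C^{1,1}$ estimate in the plane. In higher dimensions the method of Crandall and Rabinowitz \cite{CR} gives more integrability under additional assumptions on $f$ (see also \cite{FF}).

We prove that in high dimensions the radial exponent (\ref{qN}) is the correct one for every $f$, with no symmetry assumption. We also obtain an explicit exponent larger than $2$ in every dimension.

\begin{theorem}\label{main}
There is an absolute constant $N_0$ with the following property. Let $N\geq N_0$, let $f$ satisfy (\ref{hyp}) and let $\Omega\subset\real^N$ be a smooth bounded domain. Then
$$
u^\ast\in W^{2,q}_{\loc}(\Omega)\ \mbox{ and }\ f(u^\ast)\in L^q_{\loc}(\Omega)\quad\mbox{ for every }\ 1\leq q<\frac{2N}{N-2\sqrt{N-1}} .
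$$
If $\Omega$ is convex, then $u^\ast\in W^{2,q}(\Omega)$ and $f(u^\ast)\in L^q(\Omega)$ for the same values of $q$.
\end{theorem}

\begin{theorem}\label{all}
Let $N\geq3$, and let $f$ satisfy (\ref{hyp}) except possibly for the convexity. Then the conclusions of Theorem \ref{main} hold for
$$
1\leq q<\tilde q_N:=\frac{2\sqrt N}{\sqrt N-\sqrt2}.
$$
\end{theorem}

By (\ref{example}), Theorem \ref{main} is optimal. We have not computed $N_0$, and we do not reach the exponent $q_N$ for $10\leq N<N_0$.

The only property of the minimal solutions which we use in the interior is their semistability. A classical solution of
\begin{equation}\label{general}
-\Delta u=g(u),\qquad g\in C^1(\real),
\end{equation}
is semistable in an open set if $\int g'(u)\xi^2\leq\int|\nabla\xi|^2$ for every $\xi\in H^1$ with compact support in that set. Theorems \ref{main} and \ref{all} are consequences of the following a priori estimate.

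\begin{theorem}\label{apriori}
Let $g$ be nondecreasing and let $u\in C^2(B_1)$ be a semistable solution of (\ref{general}) in $B_1\subset\real^N$. Assume that either
\begin{enumerate}
\item[(i)] $N\geq3$ and $2\leq q<\tilde q_N$, or
\item[(ii)] $N\geq N_0$, $g$ is nonnegative and convex, and $2\leq q<q_N$.
\end{enumerate}
Then, with a constant $C$ depending only on $N$ and $q$,
\begin{equation}\label{estimate}
\Vert D^2u\Vert_{L^q(B_{1/2})}\leq C\Vert\nabla u\Vert_{L^2(B_1)} .
\end{equation}
\end{theorem}

The monotonicity of $g$ cannot be dropped: if one only assumes $g\geq0$, then (\ref{estimate}) fails for every $q>1$ \cite[Theorem 1.3]{HZZ}.

The test functions of \cite{CC,CFRS} are built on the derivative of $u$ along the rays from a fixed point. They control the solution near one point at a time, whereas an $L^q$ estimate must control all the peaks of $u$ together. To prove (ii) we use instead the function
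$$
k=-\frac{\Delta u}{N}+\frac1{\sqrt{N(N-1)}}\left|D^2u-\frac{\Delta u}N I\right| .
$$
For a radial solution with $g,g'\geq0$ it equals $-u_r/r$, so that $k\,r^{-\kappa}$ is the test function of \cite{CC}. But $k$ does not refer to a center, and so we can replace $r^{-\kappa}$ by a power of an arbitrary Riesz potential.

Both parts of Theorem \ref{apriori} rely on the next lemma. From now on $N\geq3$, and we write
$$
h=g(u)=-\Delta u,\qquad V=g'(u)\geq0 .
$$
Let $\Phi$ be the fundamental solution of $-\Delta$ in $\real^N$. For a bounded function or vector field $F$ with compact support, let
$$
\Vert F\Vert_\ast^2=\iint\Phi(x-y)\,F(x)\cdot F(y)\,dx\,dy=\Vert\nabla(\Phi\ast F)\Vert_2^2 .
$$
This is the norm dual to $\Vert\nabla\xi\Vert_2$. The point of the lemma is that the constant $\vartheta$ can be taken smaller than $1$. The reflection in its proof comes from H\'elein's proof of the planar isoperimetric inequality \cite{He}.

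\begin{lemma}\label{green}
Let $0<\delta<1$ and $\vartheta=(1+\delta)\sqrt{(N-2)/N}$. There is $R=R(N,\delta)\geq16$ such that the following holds whenever $g$ is nondecreasing and $u\in C^2(B_R)$ is a semistable solution of (\ref{general}) in $B_R$.
\begin{enumerate}
\item[(i)] $\Vert\sqrt V\,w\Vert_\ast\leq(1+\delta)\Vert w\Vert_2$ for every bounded function or vector field $w$ supported in $B_4$.
\item[(ii)] If $\psi\geq0$ is continuous, $\Psi'=\psi\sqrt{g'}$, and $\eta$ is Lipschitz and supported in $B_4$, then
$$
\Vert\eta\Psi(u)\Vert_2\leq\vartheta\Vert\eta\psi(u)\nabla u\Vert_2+3\Vert\Psi(u)\nabla\eta\Vert_\ast .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\chi$ be equal to $1$ in $B_4$, to $\log(R/(2|x|))/\log(R/8)$ in $B_{R/2}\setminus B_4$, and to $0$ elsewhere. By semistability and Hardy's inequality, every $\xi\in\dot H^1(\real^N)$ satisfies
$$
\Vert\sqrt V\xi\Vert_{L^2(B_4)}\leq\Vert\nabla(\chi\xi)\Vert_2\leq\Big(1+\frac2{(N-2)\log(R/8)}\Big)\Vert\nabla\xi\Vert_2\leq(1+\delta)\Vert\nabla\xi\Vert_2
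$$
if $R$ is large. Statement (i) is the dual inequality.

(ii) Let $F=\eta\Psi'(u)\nabla u$ and $F_1=\Psi(u)\nabla\eta$, so that $F+F_1=\nabla(\eta\Psi(u))$. Let $P$ be the projection onto gradient fields, whose Fourier multiplier is $\xi\otimes\xi/|\xi|^2$. It is orthogonal for $\Vert\cdot\Vert_\ast$. The kernel $\Phi(x)x_ix_j/|x|^2=-x_j\partial_i\Phi/(N-2)$ has the multiplier
$$
\frac1{N-2}\,\partial_{\xi_j}\frac{\xi_i}{|\xi|^2}=\frac1{(N-2)|\xi|^2}\Big(\delta_{ij}-2\frac{\xi_i\xi_j}{|\xi|^2}\Big).
$$
Put $\nu=(x-y)/|x-y|$. Since the matrix $I-2\nu\otimes\nu$ is orthogonal,
\begin{align*}
\Vert\,|F|\,\Vert_\ast^2&\geq\iint\Phi(x-y)\,F(x)\cdot(I-2\nu\otimes\nu)F(y)\,dx\,dy\\
&=\frac N{N-2}\Vert PF\Vert_\ast^2+\frac{N-4}{N-2}\Vert F-PF\Vert_\ast^2 .
\end{align*}
We have $\Vert F-PF\Vert_\ast\leq\Vert F_1\Vert_\ast$ and $\Vert PF\Vert_\ast\geq\Vert\eta\Psi(u)\Vert_2-\Vert F_1\Vert_\ast$. As $\frac{N-4}{N-2}\geq-1$, it follows that
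$$
\sqrt{\tfrac N{N-2}}\,\Vert\eta\Psi(u)\Vert_2\leq\Vert\,|F|\,\Vert_\ast+(1+\sqrt3)\Vert F_1\Vert_\ast .
$$
It remains to apply (i) to $|F|=\sqrt V\,|\eta\psi(u)\nabla u|$.
\end{proof}

By scaling and covering, (\ref{estimate}) follows once we bound $D^2u$ in $L^q$ of some fixed neighborhood of the origin by $C\Vert\nabla u\Vert_{L^2(B_R)}$, for solutions which are semistable in a large ball $B_R$, $R=R(N,q)$. By the Calder\'on--Zygmund estimate, it is enough to bound $h$ in this way.

Section \ref{secall} contains the proof of Theorem \ref{apriori}(i), and Section \ref{sechigh} that of Theorem \ref{apriori}(ii). In Section \ref{secext} we return to the extremal solution and deduce Theorems \ref{main} and \ref{all}.

\section{The case $N\geq3$}\label{secall}

\noindent{\bf Proof of Theorem \ref{apriori}(i).} For $q\geq2$, the condition $q<\tilde q_N$ is equivalent to $(N-2)q^2<4N(q-1)$. Hence we can fix $\delta$ in Lemma \ref{green} so that
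\begin{equation}\label{choice}
\frac{\vartheta^2}{q-1}<\frac4{q^2}.
\end{equation}
Let $u$ be semistable in the corresponding ball $B_R$, and let $L=\Vert\nabla u\Vert_{L^2(B_R)}$. Here and in the next section, $\zeta\in C_c^\infty(B_3)$ is a fixed function with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_2$.

Suppose first that $q=2$, so that $\vartheta<1$. We take $\Psi=g$, $\psi=\sqrt{g'}$ and $\eta=\zeta$. Integrating by parts,
$$
\int\zeta^2V|\nabla u|^2=\int\zeta^2h^2-2\int\zeta h\,\nabla\zeta\cdot\nabla u\leq\big(\Vert\zeta h\Vert_2+CL\big)^2 .
$$
Moreover $\Vert h\nabla\zeta\Vert_\ast\leq CL$, because
$$
\int h\,\xi\,\partial_i\zeta=\int\nabla u\cdot\nabla(\xi\,\partial_i\zeta)\leq CL\Vert\nabla\xi\Vert_2\quad\mbox{ for all }\xi\in C_c^\infty(\real^N).
$$
Lemma \ref{green} gives $\Vert\zeta h\Vert_2\leq\vartheta\Vert\zeta h\Vert_2+CL$, and this proves (\ref{estimate}) for $q=2$.

Suppose now that (\ref{estimate}) is known for an exponent $p\geq2$, and that $p<q\leq p(N+2)/N$. Then $1/p-1/N<1/q$, and the Sobolev inequality yields
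\begin{equation}\label{induction}
\Vert h\Vert_{L^{qN/(N+2)}(B_4)}+\Vert\nabla u\Vert_{L^q(B_4)}\leq CL .
\end{equation}
We take $\Psi=\frac2q|g|^{q/2-1}g$, $\psi=|g|^{q/2-1}\sqrt{g'}$ and $\eta=\zeta^q$. Let $J=\int\eta^2|h|^q$. Since $\eta|\nabla\eta|\leq C\eta^{2(q-1)/q}$, H\"older's inequality and (\ref{induction}) give
$$
(q-1)\Vert\eta\psi(u)\nabla u\Vert_2^2=\int\eta^2\,\nabla(|h|^{q-2}h)\cdot\nabla u\leq J+CLJ^{1-1/q}.
$$
By the dual Sobolev inequality and (\ref{induction}),
$$
\Vert\Psi(u)\nabla\eta\Vert_\ast\leq C\Vert\,|h|^{q/2}\Vert_{L^{2N/(N+2)}(B_4)}\leq CL^{q/2}.
$$
Lemma \ref{green} now reads
$$
\frac2qJ^{1/2}\leq\frac\vartheta{\sqrt{q-1}}\big(J+CLJ^{1-1/q}\big)^{1/2}+CL^{q/2},
$$
and (\ref{choice}) implies $J\leq CL^q$. Every $q<\tilde q_N$ is reached in finitely many such steps. \qed

\medskip

When $g$ is convex, the same lemma gives a Caccioppoli inequality for $h$ with an arbitrary weight. As in \cite{Ne}, we also test the semistability with the nonlinearity itself.

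\begin{proposition}\label{caccioppoli}
Let $g$ be nonnegative, nondecreasing and convex, and let $u\in C^2(B_R)$ be a semistable solution of (\ref{general}), with $R=R(N)$ large. Then every Lipschitz function $\eta$ supported in $B_4$ satisfies
$$
\int\eta^2|\nabla h|^2\leq C(N)\int h^2|\nabla\eta|^2 .
$$
\end{proposition}

\begin{proof}
Fix $\delta$ so that $\vartheta<1$. Let $t_0=\min_{\overline{B_4}}u$, $\Psi(t)=\int_{t_0}^t(g')^{3/2}$ and $K(t)=\int_{t_0}^t(g')^2$. Since $g'$ is nondecreasing and $g(t_0)\geq0$, we have in $B_4$
$$
0\leq\Psi(u)\leq\sqrt V\,h,\qquad 0\leq K(u)\leq\sqrt V\,\Psi(u)\leq Vh .
$$
Put $X=\Vert\eta\nabla h\Vert_2$ and $Y=\Vert h\nabla\eta\Vert_2$. Semistability gives $\Vert\sqrt V\eta h\Vert_2\leq X+Y$. Part (i) of Lemma \ref{green} gives $\Vert\Psi(u)\nabla\eta\Vert_\ast\leq2Y$, and then part (ii) with $\psi=g'$ gives $\Vert\eta\Psi(u)\Vert_2\leq\vartheta X+6Y$. Therefore
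\begin{align*}
X^2=\int\eta^2\,\nabla K(u)\cdot\nabla u&=\int\eta^2hK(u)-2\int\eta K(u)\nabla\eta\cdot\nabla u\\
&\leq(X+Y)(\vartheta X+6Y)+2XY .
\end{align*}
As $\vartheta<1$, we conclude that $X\leq CY$.
\end{proof}

\section{The case $N\geq N_0$}\label{sechigh}

In this section $g$ is nonnegative, nondecreasing and convex, and
$$
n=N-1,\qquad s=\sqrt{N-1}.
$$
Note that $(s-1)^2=N-2s$. For a symmetric matrix $M$ we define
$$
H=\frac{\tr M}N,\qquad\rho=\frac{|M-HI|}{\sqrt{Nn}},\qquad k=H+\rho ,
$$
where $|X|^2=X:X$ and $X:Y=\sum X_{ij}Y_{ij}$. If $\rho>0$ we write
$$
M=HI-n\rho E,\qquad\mbox{so that}\quad\tr E=0,\quad|E|^2=N/n .
$$
By the Cauchy--Schwarz inequality, the eigenvalues of $E$ lie in $[-1,1]$. Let $X^\perp=X-\frac1N(\tr X)I-\frac nN(E:X)E$ be the component of a symmetric matrix $X$ orthogonal to $I$ and $E$. The derivatives with respect to $M$ in the direction $X$ are
\begin{equation}\label{variations}
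H'=\frac{\tr X}N,\qquad\rho'=-\frac{E:X}N,\qquad E'=-\frac{X^\perp}{n\rho},\qquad\rho''=\frac{|X^\perp|^2}{Nn\rho}.
\end{equation}

We apply these definitions to $M=-D^2u$, where $u$ is a classical solution of (\ref{general}). Then $H=h/N\geq0$. Since $h\in C^1$, the matrix $M$ is continuous and belongs to $W^{1,2}_{\loc}$. The derivatives $\partial_lM_{ij}$ are symmetric in all three indices. We set
$$
G=\frac1{Nn\rho}\sum_{l=1}^N\big|(\partial_lM)^\perp\big|^2\ \mbox{ where }\rho>0,\qquad G=0\ \mbox{ where }\rho=0 .
$$

\begin{lemma}\label{subsolution}
If $u$ is semistable, then every Lipschitz function $\eta$ with compact support satisfies
$$
\int\eta^2kG\leq\int k^2|\nabla\eta|^2 .
$$
\end{lemma}

\begin{proof}
For smooth convex $g$ we have $D^2(g(u))\geq g'(u)D^2u$ as symmetric matrices. By approximation this holds in the sense of distributions for convex $g\in C^1$. Hence $\Delta M=D^2h\geq-VM$.

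Let $\rho_\varepsilon=\sqrt{\rho^2+\varepsilon^2}$. Then $k_\varepsilon=H+\rho_\varepsilon$ is a smooth convex function of $M$. Its gradient $\frac1N(I-\frac\rho{\rho_\varepsilon}E)$ is positive semidefinite. Where $\rho>0$, its second derivative in the direction $X$ is at least $|X^\perp|^2/(Nn\rho_\varepsilon)$. Applying the chain rule to mollifications of $M$ and passing to the limit, we obtain
$$
\Delta k_\varepsilon+V\Big(H+\frac{\rho^2}{\rho_\varepsilon}\Big)\geq\frac\rho{\rho_\varepsilon}G
$$
in the sense of distributions. Letting $\varepsilon\to0$ gives $\Delta k+Vk\geq G$. We test this inequality with $k\eta^2\geq0$ and find
$$
\int\eta^2kG\leq\int Vk^2\eta^2-\int|\nabla(k\eta)|^2+\int k^2|\nabla\eta|^2 .
$$
The lemma follows from the semistability with $\xi=k\eta$.
\end{proof}

The next lemma is the main step. It bounds $kG$ from below, up to a divergence, with the sharp constant. It is purely algebraic: it uses only that $H\geq0$ and that $\partial_lM_{ij}$ is symmetric.

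\begin{lemma}\label{algebra}
There is an absolute constant $N_0\geq11$ such that, for each $N\geq N_0$, there exists a map $M\mapsto A(M)$ from the symmetric matrices with nonnegative trace to the symmetric matrices with the following properties. It is Lipschitz on bounded sets, and $|A|\leq C(N)k^2$. For $M=-D^2u$, at almost every point,
\begin{equation}\label{first}
A:\big((\tr\Sigma)I-(N+2-s)\Sigma\big)\geq0
\end{equation}
for every positive semidefinite matrix $\Sigma$, and
\begin{equation}\label{second}
kG+m\cdot\dv A+A:\big(|m|^2I-(2+2\kappa)\,m\otimes m\big)\geq(\kappa^2+s-1-\kappa)\,k^2|m|^2
\end{equation}
for every $m\in\real^N$ and every $\kappa\in(0,s-1)$.
\end{lemma}

\begin{proof}
Let $\theta\in(0,1/2]$ be a parameter, to be fixed in Step 4. In this proof the constants $C$, and those implicit in $O(\cdot)$, are absolute. In particular they do not depend on $N$, $\theta$ or $M$. All polynomials have bounded degree, and for a polynomial the notation $O(\cdot)$ refers to its coefficients.

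\medskip
\noindent{\it Step 1. Definition of $A$.} For $H,\rho\geq0$ consider the polynomial in $t$
$$
a_0(t)=H^2+H\rho\,(4-4t^2+2t^3)+\rho^2(3-2t^4)+\theta\rho\,(H+2\rho)\,t(1-t^2).
$$
It satisfies $a_0(1)=k^2$, $a_0(0)=k^2+2k\rho$ and $a_0(-1)=(H-\rho)^2$. Let $a=a_0+a_1$, where $a_1$ is the polynomial in $t$ of degree at most two for which
\begin{equation}\label{nodes}
a(1)=k^2,\qquad a(-1/n)=k^2+\frac{2N}nk\rho,\qquad a(-1)=\varphi(H-\rho).
\end{equation}
Here $\varphi(y)=y^2-y_-^2/N$ and $y_-=\max\{-y,0\}$. Each coefficient of $a_1$ is a linear combination of $H\rho$, $\rho^2$ and $(H-\rho)_-^2$, with numerical factors $O(1/N)$. Denoting partial derivatives by subscripts, we thus have
\begin{equation}\label{sizes}
a=k^2+O(k\rho),\quad a_H,\,a_\rho=O(k),\quad a_1=O(k\rho/N),\quad(a_1)_H=O(k/N).
\end{equation}
By (\ref{nodes}), the polynomial $a_H-ta_\rho$ vanishes at $t=\pm1$. Hence
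\begin{equation}\label{omega}
a_H(t)-t\,a_\rho(t)=(1-t^2)\,\omega(t)
\end{equation}
for a polynomial $\omega=O(k)$.

We define $A=a(E)$ if $\rho>0$, and $A=H^2I$ if $\rho=0$. This map is continuous. It is $C^1$ where $\rho>0$, with derivative bounded by a multiple of $k$ depending on $N$, by (\ref{variations}) and (\ref{sizes}). So it is Lipschitz on bounded sets, and $A(-D^2u)\in W^{1,2}_{\loc}$.

Almost everywhere on $\{\rho=0\}$ we have $\partial_lM_{ij}=\delta_{ij}\partial_lH$ and $\dv A=2H\nabla H$. The symmetry of $\partial_lM_{ij}$ then forces $\nabla H=0$. At such points (\ref{first}) holds because $s\geq2$, and (\ref{second}) holds because $N-2-2\kappa\geq(s-1)^2\geq\kappa^2+s-1-\kappa$. From now on we consider a point where $\rho>0$, and we choose coordinates in which $E$ is diagonal at that point, with entries $e_1,\dots,e_N$.

\medskip
\noindent{\it Step 2. The divergence of $A$.} Fix $i$ and write $e=e_i$. Let $x\in\real^N$ be the diagonal of $\partial_iM$, and let $z$ be the diagonal of $(\partial_iM)^\perp$. Thus $z$ is the projection of $x$ orthogonally to $(1,\dots,1)$ and $(e_1,\dots,e_N)$, and
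\begin{equation}\label{zi}
z_i=\frac nN(1-e^2)\,x_i-\frac1N\sum_{j\neq i}(1+nee_j)\,x_j .
\end{equation}
The projection of the $i$-th basis vector has squared length $\frac nN(1-e^2)$. Hence $z_i^2\leq(1-e^2)|z|^2$.

By symmetry, $\partial_jM_{ij}=x_j$. Let $a[t,\tau]=(a(t)-a(\tau))/(t-\tau)$, which is a polynomial in $(t,\tau)$. From (\ref{variations}) we get
$$
(\dv A)_i=\frac1N\sum_{j=1}^N\big(a_H(e)-e_ja_\rho(e)\big)x_j-\frac{a_t(e)}{n\rho}z_i-\sum_{j\neq i}\frac{a[e,e_j]}{n\rho}x_j .
$$
We eliminate $x_i$ by means of (\ref{omega}) and (\ref{zi}). This gives
\begin{equation}\label{div}
n\,(\dv A)_i=\sum_{j\neq i}c(e,e_j)\,x_j+\tilde c(e)\,z_i ,
\end{equation}
where $\tilde c=\omega-a_t/\rho$ and
$$
c(t,\tau)=\frac nN\big(a_H(t)-\tau a_\rho(t)\big)+\frac{1+nt\tau}N\,\omega(t)-\frac{a[t,\tau]}\rho .
$$
Both polynomials are $O(k)$, by (\ref{sizes}).

The matrices $(\partial_lM)^\perp$ and $\partial_lM$ have the same off-diagonal entries. In the definition of $G$ we keep the diagonal entries and the entries $\partial_jM_{ij}$, $\partial_jM_{ji}$ with $j\neq i$. Then $G\geq\sum_iG_i$, where
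$$
G_i=\frac1{Nn\rho}\Big(2\sum_{j\neq i}x_j^2+|z|^2\Big)
$$
and $x,z$ are the vectors attached to the index $i$. By (\ref{div}) and Young's inequality,
$$
kG_i+m_i(\dv A)_i\geq-m_i^2\,\frac{N\rho}{8nk}\Big(\sum_{j\neq i}c(e,e_j)^2+2(1-e^2)\,\tilde c(e)^2\Big).
$$
Consequently the left-hand side of (\ref{second}) is at least
\begin{equation}\label{lower}
\sum_im_i^2\Big(S_i+(s-1)^2k^2+2(s-1-\kappa)\,a(e_i)\Big),
\end{equation}
where
$$
S_i=\tr A-2s\,a(e)-(s-1)^2k^2-\frac{N\rho}{8nk}\Big(\sum_{j\neq i}c(e,e_j)^2+2(1-e^2)\,\tilde c(e)^2\Big).
$$
We will show that $S_i\geq0$.

\medskip
\noindent{\it Step 3. Reduction to one variable, and the endpoints.} The $n$ numbers $e_j$, $j\neq i$, have mean $-e/n$, and
$$
\sum_{j\neq i}\Big(e_j+\frac en\Big)^2=\frac Nn(1-e^2).
$$
We expand $a(e_j)$ and $c(e,e_j)^2$ around this mean. The linear terms cancel in the sum, and (\ref{sizes}) yields
\begin{equation}\label{taylor}
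S_i=S(e)+O\big(k\rho(1-e^2)\big),
\end{equation}
where $S$ is the polynomial
$$
S(t)=n\,a(-t/n)+(1-2s)\,a(t)-(s-1)^2k^2-\frac{N\rho}{8k}\,c(t,-t/n)^2 .
$$
Using (\ref{sizes}) again, we have $c(t,-t/n)=c_0(t)+O(k/N)$, with
\begin{align*}
c_0(t)&=(a_0)_H(t)-\frac{a_0(t)-a_0(0)}{\rho t}\\
&=H(2+4t-2t^2)+4\rho(1-t^2+t^3)-\theta(1-t^2)\big(H+(2-t)\rho\big).
\end{align*}
Observe that $c_0(\pm1)=\pm4k$.

We claim that $S(\pm1)\geq0$ for large $N$. By (\ref{nodes}), $a_H(1)=a_\rho(1)=2k$ and $a[1,-1/n]=-2k\rho$. Therefore $c(1,-1/n)=4k$ and
$$
S(1)=nk^2+2Nk\rho+(1-2s)k^2-(s-1)^2k^2-2Nk\rho=0 .
$$
At $t=-1$, let $\varphi$ and $\varphi'$ be evaluated at $H-\rho$. We have $a_H(-1)=-a_\rho(-1)=\varphi'$, and so
$$
\bar c:=c(-1,1/n)=\varphi'-\frac n{N\rho}\big(a(1/n)-\varphi\big).
$$
Solving for $a(1/n)$ and completing the square, we find
$$
S(-1)=(s-1)^2(\varphi-k^2)+N\rho\,(\varphi'+2k)-\frac{N\rho}{8k}(\bar c+4k)^2 .
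$$
The last term is $O(k\rho/N)$, since $\bar c=c_0(-1)+O(k/N)$. Put $y=(H-\rho)_-$, so that $y\leq\rho$ and $2H+y\geq k$. The first two terms add up to
$$
8sH\rho+2\rho y-\frac{(s-1)^2}Ny^2\geq\rho\,(8sH+y)\geq k\rho .
$$
This proves the claim.

\medskip
\noindent{\it Step 4. The sign of $S_i$.} Since $n+1-2s=(s-1)^2$ and $a_0(0)=k^2+2k\rho$, it follows from (\ref{sizes}) that
$$
S(t)=\frac{N\rho}{8k}\big(16k^2-c_0(t)^2\big)+T(t),
$$
where $T$ is a polynomial with $T=O(sk\rho)$. By Step 3, $T(\pm1)=S(\pm1)\geq0$. The difference between $T$ and its linear interpolant at $\pm1$ is divisible by $1-t^2$. Hence $T(t)\geq-Csk\rho(1-t^2)$ on $[-1,1]$.

On the other hand, for $|t|\leq1$ we have
\begin{align*}
4k-c_0&=2H(1-t)^2+4\rho t^2(1-t)+\theta(1-t^2)\big(H+(2-t)\rho\big)\geq\theta k(1-t^2),\\
4k+c_0&=(1+t)\big(2H(3-t)+4\rho(2-2t+t^2)\big)-\theta(1-t^2)\big(H+(2-t)\rho\big)\\
&\geq4k(1+t)-3\theta k(1-t^2)\geq\theta k(1-t^2).
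\end{align*}
One of these two quantities is at least $4k$, so their product is at least $4\theta k^2(1-t^2)$. Together with (\ref{taylor}), this gives
$$
S_i\geq\Big(\frac{N\theta}2-C_1s\Big)k\rho\,(1-e^2)
$$
with an absolute constant $C_1$. We now fix $\theta=2C_1/s$, which is at most $1/2$ for large $N$. Then $S_i\geq0$.

\medskip
\noindent{\it Step 5. Conclusion.} Since $|a(e_i)|\leq Ck^2$, the coefficient of $m_i^2$ in (\ref{lower}) is at least
$$
\kappa^2k^2+(s-1-\kappa)(s-1+\kappa-2C)\,k^2 .
$$
This proves (\ref{second}) for large $N$.

Inequality (\ref{first}) amounts to $\tr A\geq(N+2-s)\,a(e_i)$ for every $i$. Since $\sum e_j=0$ and $\sum e_j^2\leq2$, we have $\tr A=Na_0(0)+O(k^2)$. For $|t|\leq1$,
$$
a_0(t)-a_0(0)\leq k\rho\,(2\theta|t|-2t^4)\leq2\theta^{4/3}k^2 .
$$
As $a_0(0)\geq k^2$, we obtain
$$
\tr A-(N+2-s)\,a(e_i)\geq\big(s-C-2N\theta^{4/3}\big)k^2 .
$$
The right-hand side is positive for large $N$, because $N\theta^{4/3}=O(N^{1/3})$.
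\end{proof}

In the rest of the section $N\geq N_0$ and $0<\kappa<s-1$. The solution $u$ is semistable in $B_R$, with $R$ as in Proposition \ref{caccioppoli}, and $L=\Vert\nabla u\Vert_{L^2(B_R)}$. Constants may depend on $N$ and $\kappa$.

\begin{proposition}\label{weighted}
Let $\mu$ be a probability measure with a smooth density supported in $B_1$. Let $\beta=N-s$ and $Z(x)=\int|x-y|^{-\beta}d\mu(y)$. Then
$$
\int_{B_2}Z^{2\kappa/\beta}\,|\nabla h|^2\leq CL^2,
$$
where $C$ does not depend on $\mu$.
\end{proposition}

\begin{proof}
The function $Z$ is smooth and positive. Since $\beta+2<N$, it can be differentiated twice under the integral sign. For fixed $x$, let $m(x)$ and $\Sigma(x)$ be the mean and the covariance matrix of the vector $(x-y)/|x-y|^2$ with respect to the probability measure $Z(x)^{-1}|x-y|^{-\beta}d\mu(y)$. Then $\nabla Z=-\beta Zm$ and
$$
Dm=(|m|^2+\tr\Sigma)I-(\beta+2)(m\otimes m+\Sigma)+\beta\,m\otimes m .
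$$
Thus $W=Z^{\kappa/\beta}$ satisfies $\nabla W=-\kappa Wm$ and
$$
D(W^2m)=W^2\Big(|m|^2I-(2+2\kappa)\,m\otimes m+(\tr\Sigma)I-(N+2-s)\Sigma\Big).
$$
Adding (\ref{first}) and (\ref{second}), we get almost everywhere
$$
W^2kG+\dv(W^2Am)\geq(\kappa^2+s-1-\kappa)\,W^2k^2|m|^2 .
$$
We multiply by $\zeta^2$ and integrate. On the support of $\nabla\zeta$ we have $W\leq1$ and $|m|\leq1$. Hence, with $\eta=\zeta W$, Lemma \ref{subsolution} gives
\begin{align*}
(\kappa^2+s-1-\kappa)\int\eta^2k^2|m|^2&\leq\int k^2|\nabla\eta|^2+C\int_{B_3}k^2\\
&\leq\kappa^2\int\eta^2k^2|m|^2+C\int_{B_3}k^2 .
\end{align*}
By Theorem \ref{apriori}(i) with $q=2$, we have $\int_{B_3}k^2\leq CL^2$. Since $\kappa<s-1$, it follows that $\int k^2|\nabla\eta|^2\leq CL^2$. Finally $0\leq h\leq Nk$, and Proposition \ref{caccioppoli} completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{apriori}(ii).} Given $q<q_N=2N/(N-2s)$, we choose $\kappa\in(0,s-1)$ such that
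\begin{equation}\label{alpha}
\alpha:=1+\kappa-\frac N2+\frac Nq>0 .
\end{equation}
Let $\gamma=2\kappa/\beta\in(0,1)$ and $p=2/(1-\gamma)$. We have
$$
1+\kappa-\frac N2+\frac Np=\frac{N-s(1+\kappa)}\beta>0 .
$$
So (\ref{alpha}) also holds for the exponent $p$, and we may assume that $q\geq p$.

Fix a cube $Q_0\subset B_1$ centered at the origin. Divide it into $2^{jN}$ equal cubes $Q$, of side $\ell=\ell_j$, and put
$$
w_Q=\Big(\frac1{|Q|}\int_Q|\nabla h|^2\Big)^{1/2}.
$$
We may assume that these numbers do not all vanish. We apply Proposition \ref{weighted} to a measure $\mu$ which gives each cube the mass $\mu_Q=w_Q^p/\sum_{Q'}w_{Q'}^p$. On $Q$ we have $Z\geq\mu_Q(\sqrt N\ell)^{-\beta}$. Since $p\gamma+2=p$, we obtain
$$
\ell^{N-2\kappa}\Big(\sum_Qw_Q^p\Big)^{2/p}=\sum_Q(\mu_Q\ell^{-\beta})^\gamma\,\ell^Nw_Q^2\leq CL^2 .
$$

Let $h_j$ be the function which on each cube $Q$ equals the mean of $h$ over $Q$. By Poincar\'e's inequality, $|h_{j+1}-h_j|\leq C\ell w_Q$ on $Q$. As $q\geq p$,
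$$
\Vert h_{j+1}-h_j\Vert_{L^q(Q_0)}\leq C\ell^{1+N/q}\Big(\sum_Qw_Q^p\Big)^{1/p}\leq CL\,\ell_j^{\alpha}.
$$
The right-hand side is summable in $j$, by (\ref{alpha}). Moreover $h_j\to h$ uniformly, and $|h_0|\leq CL$ by Theorem \ref{apriori}(i). Hence $\Vert h\Vert_{L^q(Q_0)}\leq C(N,q)L$, which implies (\ref{estimate}). \qed

\section{$W^{2,q}$ and $W^{1,q}$ estimates for the extremal solution}\label{secext}

We need two known estimates. First, if $g\geq0$ and $u\in C^2(B_1)$ is a semistable solution of (\ref{general}), then by \cite[Theorem 1.2]{CFRS}
\begin{equation}\label{energy}
\Vert\nabla u\Vert_{L^2(B_{1/2})}\leq C(N)\Vert u\Vert_{L^1(B_1)} .
\end{equation}
Second, let $\Omega$ be smooth, bounded and convex. The method of moving planes gives constants $r,C>0$, depending only on $\Omega$, such that every positive classical solution of (\ref{general}) in $\Omega$ which vanishes on $\partial\Omega$ satisfies
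\begin{equation}\label{planes}
u(x)\leq C\Vert u\Vert_{L^1(\Omega)}\quad\mbox{ if }\ \mathrm{dist}(x,\partial\Omega)<r
\end{equation}
(see \cite[Proposition 3.2]{C4}).

\medskip
\noindent{\bf Proof of Theorems \ref{main} and \ref{all}.} We may assume that $q\geq2$. We extend $f$ to $t<0$ by $f(t)=f(0)\exp(tf'(0)/f(0))$. The extension is $C^1$, positive and nondecreasing, and it is convex if $f$ is convex. The minimal solutions are semistable, and $\Vert u_\lambda\Vert_{L^1(\Omega)}\leq\Vert u^\ast\Vert_{L^1(\Omega)}$. By (\ref{energy}) and Theorem \ref{apriori} with $g=\lambda f$, they are bounded in $W^{2,q}(\Omega')$ for each $\Omega'\Subset\Omega$, uniformly in $\lambda\in(0,\lambda^\ast)$.

If $\Omega$ is convex, (\ref{planes}) shows that $\lambda f(u_\lambda)$ is also uniformly bounded near $\partial\Omega$. It is then bounded in $L^q(\Omega)$, and the global Calder\'on--Zygmund estimate bounds $u_\lambda$ in $W^{2,q}(\Omega)$.

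We now let $\lambda\uparrow\lambda^\ast$. The statements on $u^\ast$ follow by weak compactness, and those on $f(u^\ast)$ by monotone convergence. \qed

\medskip

The Sobolev embedding now gives the radial exponents of \cite{CC} for $u^\ast$ and its gradient. They are optimal by (\ref{example}).

\begin{corollary}
Under the hypotheses of Theorem \ref{main},
$$
u^\ast\in W^{1,q}_{\loc}(\Omega)\ \mbox{ for }\ q<\frac{2N}{N-2\sqrt{N-1}-2},
$$
$$
u^\ast\in L^{q}_{\loc}(\Omega)\ \mbox{ for }\ q<\frac{2N}{N-2\sqrt{N-1}-4}.
$$
Both statements hold up to the boundary if $\Omega$ is convex.
\end{corollary}

\begin{remark}
Two questions are not settled here. For $10\leq N<N_0$, our results only place the optimal interior exponent between $\tilde q_N$ and $q_N$. The restriction to large $N$ comes only from the algebraic Lemma \ref{algebra}. We also do not treat the regularity up to the boundary of nonconvex domains.
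\end{remark}

\end{document}
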